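# The Massless Electron Limit in Collisionless Plasmas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limit of vanishing electron mass for the three-dimensional two-species Vlasov–Poisson system without collisions. We consider spherically symmetric plasmas whose electrons start from a monotone equilibrium in a single potential well. We prove that bounded finite-energy weak solutions converge strongly, at the optimal rate $\sqrt{m_e/m_i}$, to an ion model in which every electron keeps its radial action. No smallness is assumed. Convergence lasts as long as the well remains nondegenerate, which is for all time under an explicit condition on the data.

The limit is not the Vlasov–Poisson system with thermalized electrons: even for exactly Maxwellian data, the Maxwell–Boltzmann law fails at once if the ions carry a current. The proof extends the monotonicity estimates of Griffin-Pickering and Iacobelli for the Poisson–Boltzmann equation to a nonlocal electron response, and combines them with a time-dependent Casimir functional and an averaging argument.

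## 1 General Overview

### 1.1 The two-species Vlasov–Poisson system

Let $\varepsilon=\sqrt{m_e/m_i}\in(0,1]$. On the time scale of the ions, with each velocity measured in the thermal units of its species, a collisionless plasma is governed by

$$
\begin{cases}
\partial_t f+v\cdot\nabla_x f-\nabla U\cdot\nabla_v f=0,\\
\varepsilon\,\partial_t g+v\cdot\nabla_x g-\nabla(\Psi-U)\cdot\nabla_v g=0,\\
-\Delta U=\rho_f-\rho_g .
\end{cases}\tag{1.1}
$$

Here $f$ and $g$ are the ion and electron distributions, $z=(x,v)\in\mathbb R^3\times\mathbb R^3$, $\rho_f=\int f\,dv$, and $U$ vanishes at infinity.

The given potential $\Psi\ge0$ confines the electrons, as in the whole-space ion models [4, 9]. We take it smooth and radial, with $\Delta\Psi$ equal to a positive constant outside some ball. The case $\Psi=0$ is treated in Theorem 1.7. The energy of (1.1) is

$$
\mathcal E[f,g]=\int\frac{|v|^2}2f\,dz+\int\Big(\frac{|v|^2}2+\Psi\Big)g\,dz+\frac12\int|\nabla U|^2dx .
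$$

### 1.2 The massless electron limit

The standard reduced model for $\varepsilon\to0$ replaces the electron equation by the *Maxwell–Boltzmann law*

$$
\rho_g=A\,e^{(U-\Psi)/\theta},\tag{1.2}
$$

where $A$ and $\theta$ may depend on time. This gives the Vlasov–Poisson system with massless electrons (VPME).

Maxwell–Boltzmann distributions do solve the electron equation at $\varepsilon=0$, but so does every other function of the particle energy. This raises two questions. Does (1.2) hold in the limit if it holds initially? If not, what is the limit?

**Previous results.** The existing kinetic derivations select (1.2) through entropy dissipation.

- Bardos, Golse, Nguyen and Sentis [3] treat Boltzmann and BGK collisions, assuming regularity of the solutions.
- Herda [14] treats Fokker–Planck collisions.
- Flynn and Guo [6] prove the limit locally in time for the Vlasov–Poisson–Landau system.

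See [10] for a survey, and [7] for fluid models, where the pressure law is prescribed.

Without collisions, physicists have predicted since Gurevich [13] that trapped electrons conserve their adiabatic invariants instead of their temperature. The same prescription is used in stellar dynamics [19]. For one particle in a given field this is classical averaging theory [1]. In (1.1), however, the field is generated by the electrons and may oscillate on their own time scale, so that theory does not apply. We know of no earlier proof of this limit for the self-consistent system.

### 1.3 The adiabatic law

Let $X$ be the space of continuous radial functions with $\|\sigma\|_X=\sup\langle x\rangle^4|\sigma|<\infty$, and write $r=|x|$. We call a potential $W=\Psi+\Delta^{-1}\sigma$, with $\sigma\in X$, *admissible* if

$$
\kappa(W):=\inf_{r>0}\big(W''+3W'/r\big)>0 .
$$

The set $\mathcal A$ of such $\sigma$ is open and convex in $X$. Admissibility ensures that each effective potential $W+\ell/(2r^2)$ has a single nondegenerate well.

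An electron in the potential $W$ has energy $e=|v|^2/2+W(x)$, squared angular momentum $\ell=|x\wedge v|^2$, and *radial action*

$$
J_W(e,\ell)=2\int_0^\infty\big(2(e-W)-\ell/r^2\big)_+^{1/2}dr .
$$

Fix an admissible $W_0$ and a profile $G$. Let $e^0=e^0(e,\ell)$ be the energy of the orbit of $W_0$ with the same $\ell$ and the same action. Set

$$
M_W=G(e^0),\qquad n[W]=\int M_W\,dv .
$$

The limit system is

$$
\partial_tF+v\cdot\nabla_xF-\nabla\Phi\cdot\nabla_vF=0,\qquad-\Delta\Phi=\rho_F-n[W],\qquad W=\Psi-\Phi.\tag{1.3}
$$

By a solution we mean a spherically symmetric $F\in C^1$, with compact support on compact time intervals, such that $\sigma=\rho_F-n[W]$ is continuous in time with values in $\mathcal A$.

### 1.4 Main Result

**Assumption 1.1.**

- (H1) $F_0\ge0$ is spherically symmetric and $\sqrt{F_0}\in C^1_c(\mathbb R^6)$.
- (H2) $G\in C^2(\mathbb R)$ is nonincreasing, $G(-\infty)=\infty$, $G(\infty)=0$, and $|G'(s)|+|G''(s)|\le Cs^{-8}$ for $s\ge1$.
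- (H3) $W_0=\Psi-\Phi_0$ is admissible and $-\Delta\Phi_0=\rho_{F_0}-\rho_{M_0}$, where $M_0=G(|v|^2/2+W_0)$.

Only the values of $G$ on $[\min W_0,\infty)$ enter (1.3), so the condition at $-\infty$ is a convention. Maxwellian, Fermi–Dirac and compactly supported distributions are all allowed.

**Theorem 1.2.** *Under Assumption 1.1, system (1.3) has a unique maximal solution on an interval $[0,T_*)$ with datum $F_0$. Moreover:*

1. *If $T_*<\infty$, then $\kappa(W(t))\to0$ as $t\to T_*$.*
2. *Suppose that $\lambda:=\inf\Delta\Psi>0$ and $\int M_0\le\int F_0$. There is $K=K(F_0,\lambda)>0$ such that $T_*=\infty$ whenever*

$$
\sup_x\int G\big(|v|^2/2+W_0(x)-K\big)\,dv<\lambda.\tag{1.4}
$$

For Maxwellian electrons of temperature $\theta$, condition (1.4) reads $e^{K/\theta}\|\rho_{M_0}\|_\infty<\lambda$.

A *weak solution* of (1.1) is a distributional solution with $0\le f,g\in C([0,T];L^1)\cap L^\infty$ that is spherically symmetric and satisfies $\mathcal E(t)\le\mathcal E(0)<\infty$. This is the class of Arsenev's solutions [2]. We do not assume uniqueness or bounded spatial densities.

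For $s>0$ let $\gamma(s)=\min\{e:G(e)\le s\}$. We measure the initial error by

$$
\begin{aligned}
\mathcal H_0={}&\int\Big(1+\frac{|v|^2}2\Big)\big(\sqrt{f_0}-\sqrt{F_0}\big)^2dz+\frac12\|\nabla U(0)-\nabla\Phi_0\|_2^2\\
&+\int\!\!\int_{M_0}^{g_0}\Big(\frac{|v|^2}2+W_0-\gamma(s)\Big)ds\,dz .
\end{aligned}
$$

For a Maxwellian, the last term is $\theta$ times the relative entropy.

**Theorem 1.3.** *Let Assumption 1.1 hold, let $T<T_*$, and put $M(t)=M_{W(t)}$. For each $C_0$ there is $C$, independent of $\varepsilon$, with the following property. Every weak solution of (1.1) with $f_0,g_0\le C_0$ and $\mathcal H_0\le1$ satisfies*

$$
\sup_{[0,T]}\Big(\|f-F\|_{1}+\|\langle v\rangle^2(g-M)\|_{1}+\|\nabla U-\nabla\Phi\|_{2}\Big)\le C\big(\varepsilon+\sqrt{\mathcal H_0}\big).\tag{1.5}
$$

**Remark 1.4 (Sharpness).** Since $M$ is even in $v$, for $\chi\in C_c^\infty(\mathbb R^3)$ we have

$$
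\varepsilon\int\chi\,(\rho_g(t)-\rho_g(0))\,dx=\int_0^t\!\!\int v\cdot\nabla\chi\,(g-M)\,dz\,ds .
$$

Hence the rate $\varepsilon$ cannot be improved unless $n[W(t)]$ is constant in time.

**Remark 1.5 (Scope).** The proof uses spherical symmetry and the single-well condition in an essential way. We do not treat electrons that cross a separatrix, as they do in periodic potentials.

#### 1.4.1 Maxwellian electrons

The first question of Section 1.2 has a negative answer.

**Corollary 1.6.** *Let Assumption 1.1 hold with $G(s)=a\exp(-s/\theta)$, and suppose that $\int vF_0\,dv\not\equiv0$. Take $(f_0,g_0)=(F_0,M_0)$. There is $t_1>0$ such that, for each $t\in(0,t_1)$, the limit of $(\rho_g(t),U(t))$ as $\varepsilon\to0$ exists and does not satisfy (1.2) for any normalization and any temperature.*

#### 1.4.2 Expansion into vacuum

**Theorem 1.7.** *Let $\Psi=0$. Assume (H1)–(H3), with admissibility replaced by the condition $W_0''+3W_0'/r>0$ on $[0,\infty)$. Assume also that $G=0$ on $[e_F,\infty)$ for some $e_F<0$. Then (1.3) has a classical solution on some interval $[0,T]$, and the conclusion of Theorem 1.3 holds on that interval.*

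**Structure of the Proof.** Our starting point is the work of Griffin-Pickering and Iacobelli [8] on the quasineutral limit. They compare rough solutions with a regular reference solution, and rely on two properties of the Poisson–Boltzmann coupling. Monotonicity gives the field the same stability estimate as for the linear Poisson equation [8, Lemma 3.4]. The electron density is also more integrable than the ion density [8, Lemma 3.5], which closes the growth estimate for the characteristics. We prove versions of both properties for the nonlocal law $n[W]$, and use them to construct the reference solution.

To compare (1.1) with that solution, we use an energy–Casimir functional in the spirit of [18], together with rearrangements at fixed angular momentum as in [17]. Our Casimir depends on time and follows the moving equilibrium. All terms of order $1/\varepsilon$ then cancel, and one linear term remains. An averaging corrector turns that term into $\varepsilon$ times a time derivative, up to errors controlled by the functional.

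**Outline of the Paper.** Section 2 collects preliminaries. Section 3 studies the field equation, and Section 4 proves the stability estimate. Section 5 bounds the densities, and Section 6 concludes.

## 2 Preliminaries

### 2.1 Potentials and densities

Let $Y$ be the space of continuous radial functions vanishing at infinity, with the supremum norm. For $\sigma\in X$, the function $\phi=\Delta^{-1}\sigma$ satisfies $\phi'=r^{-2}\int_0^rs^2\sigma\,ds$ and $\phi''=\sigma-2\phi'/r$. Thus $\phi\in C^2$ and

$$
\|\langle x\rangle\phi\|_\infty+\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty\le C\|\sigma\|_X.\tag{2.1}
$$

In particular $\Delta^{-1}:X\to Y$ is compact. We also use the standard bounds

$$
\|\phi\|_\infty\le C\|\sigma\|_1^{2/3}\|\sigma\|_\infty^{1/3},\qquad|\nabla\phi|\le C\min\big\{\|\sigma\|_1r^{-2},\ \|\sigma\|_1^{1/3}\|\sigma\|_\infty^{2/3}\big\},\tag{2.2}
$$

$$
\|\rho_k\|_{5/3}\le C\|k\|_\infty^{2/5}\Big(\int|v|^2k\,dz\Big)^{3/5}\qquad(k\ge0).\tag{2.3}
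$$

### 2.2 Orbits in an admissible potential

In this subsection and in Proposition 3.1, constants are uniform when $\|\sigma\|_X$ and $1/\kappa(W)$ are bounded.

Put $u=x\cdot v/r$, $y=r^2$ and $\Lambda(y)=2yW(\sqrt y)$. Then

$$
(x\cdot v)^2=P(y):=2ey-\Lambda(y)-\ell,\qquad\Lambda''=\tfrac12(W''+3W'/r)\asymp1 .
$$

Let $e_{\min}(\ell)=\inf_r(W+\ell/(2r^2))$. For $e\ge e_{\min}(\ell)$, the set $\{y\ge0:P\ge0\}$ is an interval $[y_-,y_+]$. We write $D=y_+-y_-$ for its length. We have

$$
P(y)=(y-y_-)(y_+-y)\,\Lambda[y_-,y,y_+],
$$

where the second divided difference is given by

$$
\Lambda[y_1,y_2,y_3]=\int_{s_1,s_2\ge0,\ s_1+s_2\le1}\Lambda''\big(s_1y_1+s_2y_2+(1-s_1-s_2)y_3\big)\,ds_1ds_2 .\tag{2.4}
$$

For $|\vartheta|\le\pi/2$ set

$$
y(\vartheta)=y_-\cos^2\vartheta+y_+\sin^2\vartheta,\qquad m(\vartheta)=\Lambda[y_-,y(\vartheta),y_+]^{-1/2}.
$$

Along the orbit, $x\cdot v=D\sin\vartheta\cos\vartheta/m$, and the time element is $m\,d\vartheta$. The radial period and the orbit average of a radial function $h$ are therefore

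$$
\tau=\int_{-\pi/2}^{\pi/2}m\,d\vartheta,\qquad\langle h\rangle(e,\ell)=\frac1\tau\int_{-\pi/2}^{\pi/2}h\big(\sqrt{y(\vartheta)}\big)\,m\,d\vartheta .
$$

Both are jointly continuous in $(\sigma,z)$, including on circular orbits ($D=0$) and at $\ell=0$. We extend $\langle h\rangle$ to $e<e_{\min}(\ell)$ by its value at $e_{\min}(\ell)$. The notation $\langle x\rangle,\langle v\rangle,\langle z\rangle$ always stands for the usual weight $(1+|\cdot|^2)^{1/2}$.

**Lemma 2.1.**

1. *We have $m,\tau\asymp1$, $\ J\asymp D^2/y_+$, $\ J+\sqrt\ell\asymp y_+$, and $1+y_+\asymp\langle z\rangle^2$.*
2. *Where $J>0$, we have $\partial_eJ_W=\tau$ and $\frac d{ds}J_{W+sh}|_{s=0}=-\tau\langle h\rangle$.*
3. *For radial $h$, we have $\int\beta(J,\ell)\,h\,dz=4\pi^2\iint\beta(J,\ell)\,\langle h\rangle\,dJ\,d\ell$.*

*Proof.* The bounds on $m$ and $\tau$ follow from (2.4). Next,

$$
J=\int_{-\pi/2}^{\pi/2}\frac{D^2\sin^2\vartheta\cos^2\vartheta}{m\,y(\vartheta)}\,d\vartheta,\qquad y_+\sin^2\vartheta\le y(\vartheta)\le y_+,
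$$

so $J\asymp D^2/y_+$. Evaluating $P$ at $0$ gives $\ell\asymp y_-y_+$, and hence $J+\sqrt\ell\asymp y_+$. The last claim in (1) follows from $e=W(\sqrt{y_+})+\ell/(2y_+)$.

Differentiating the definition of $J$ gives (2). For (3), note that on spherically symmetric functions $dz=4\pi^2dr\,du\,d\ell$, and that $dr\,du=m\,d\vartheta\,de$. ∎

Let $R_W(\cdot,\ell)$ be the inverse of $e\mapsto e^0$, extended with slope one below the bottom of the well. Let $\tau^0$ denote the period of the orbit $(e^0,\ell)$ of $W_0$. By Lemma 2.1, $\partial_ee^0=\tau/\tau^0$. So $R_W(\cdot,\ell)$ is an increasing bi-Lipschitz map of $\mathbb R$, uniformly in $\ell$.

Along a $C^1$ path of admissible potentials,

$$
\frac d{dt}R_W(s,\ell)=\langle\dot W\rangle\big(R_W(s,\ell),\ell\big).\tag{2.5}
$$

Above the bottom of the well this is Lemma 2.1(2). Below it, it is the formula for the derivative of the minimum $e_{\min}(\ell)$. Integrating (2.5) along the segment from $W_0$ to $W$ gives

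$$
|R_W(s,\ell)-s|\le\|W-W_0\|_\infty.\tag{2.6}
$$

### 2.3 Weak solutions

**Lemma 2.2.** *For a weak solution of (1.1), the masses and $L^\infty$ norms are conserved, and $\sqrt f$ solves the ion equation. The image of Lebesgue measure on $\{g(t)>0\}$ under the map $(g(t),\ell)$ does not depend on $t$.*

*Proof.* By (2.3), the densities are bounded in $L^1\cap L^{5/3}$. Hence $\nabla U$ is bounded in $W^{1,5/3}_{\rm loc}\cap L^3$, and $|\nabla U|(f+g)$ is integrable.

By the DiPerna–Lions theorem [5], bounded solutions of transport equations with divergence-free $L^1_tW^{1,1}_{\rm loc}$ fields are renormalized. So $\beta(f)$ and $\beta(g)$ solve the same equations for every $\beta\in C^1$, and by uniform approximation for every continuous $\beta$.

Now take $\beta$ Lipschitz with $\beta(0)=0$. Test with $\chi(\ell)\zeta(z/N)$, where $\chi$ is smooth and bounded and $\zeta$ is a cutoff. The forces are central, so the transport operators annihilate $\chi(\ell)$. Letting $N\to\infty$ shows that $\int\beta(g)\chi(\ell)\,dz$ is constant, and likewise for $f$. ∎

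## 3 Estimates for the Electric Field

The field equation in (1.3) can be written as

$$
\mathcal F(\sigma):=\sigma+n[\Psi+\Delta^{-1}\sigma]=\rho_F .
$$

Define

$$
M'=G'(e^0)\,\tau/\tau^0\le0,\qquad\mathcal B_Wh=\int M'\,(h-\langle h\rangle)\,dv .
$$

Operators of this form are familiar from the linear stability theory of galaxies [12].

**Proposition 3.1.**

1. *The map $\mathcal F:\mathcal A\to X$ is $C^1$, with $D\mathcal F=I+\mathcal B_W\Delta^{-1}$ and $\|\mathcal B_W\|_{Y\to X}\le C$.*
2. *If $\mathcal F(\sigma_i)=\rho_i$ for $i=1,2$, then the corresponding potentials satisfy*
$$
\|\nabla W_1-\nabla W_2\|_2\le\|\nabla\Delta^{-1}(\rho_1-\rho_2)\|_2 .
$$
3. *$\mathcal F$ is a $C^1$ diffeomorphism of $\mathcal A$ onto an open subset of $X$.*

*Proof.* (1) By (H2) and (2.6), $M_W\le C\langle z\rangle^{-14}$ and $|M'|\le C\langle z\rangle^{-16}$. This shows that $n[W]\in X$ and bounds $\mathcal B_W$.

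Let $W$ and $W+h$ be admissible. At points with $x\cdot v\ne0$, Lemma 2.1(2) gives

$$
M_{W+h}-M_W=\int_0^1\big[M'(h-\langle h\rangle)\big]_{W+sh}\,ds.\tag{3.1}
$$

By continuity this holds at every point.

For fixed $h\in Y$, joint continuity and the decay of $M'$ show that $\sigma\mapsto\mathcal B_Wh\in X$ is continuous. Since $\Delta^{-1}:X\to Y$ is compact, $\mathcal B_W\Delta^{-1}$ is continuous in operator norm. This proves (1).

(2) The function $M'$ depends only on $(J,\ell)$. Lemma 2.1(3) therefore gives

$$
\int h\,\mathcal B_Wh\,dx=\int M'\,(h-\langle h\rangle)^2dz\le0.\tag{3.2}
$$

Take $h=W_1-W_2$. By (3.1) and (3.2), $\int h\,(n[W_1]-n[W_2])\,dx\le0$. Testing the equation
$$
\Delta h+n[W_1]-n[W_2]=\rho_1-\rho_2
$$
with $-h$ yields $\|\nabla h\|_2^2\le-\int h(\rho_1-\rho_2)\,dx$, and (2) follows.

(3) The derivative $D\mathcal F$ is a compact perturbation of the identity. If $\Delta h+\mathcal B_Wh=0$ with $h\in\Delta^{-1}X$, then (3.2) forces $h=0$. So $D\mathcal F$ is invertible. Since $\mathcal F$ is injective by (2), the inverse function theorem concludes the proof. ∎

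The next bound plays the role of the gain of integrability in [8]. Its constant does not depend on $\kappa(W)$.

**Lemma 3.2.** *For admissible $W$ we have $\int n[W]\,dx=\int M_0\,dz$ and*

$$
n[W](x)\le\int G\big(|v|^2/2+W_0(x)-2\|W-W_0\|_\infty\big)\,dv.\tag{3.3}
$$

*If moreover $\mathcal F(\sigma)=\rho$ with $\|\rho\|_1=\int F_0$, then $\|n[W]\|_\infty\le C(1+\|\rho\|_\infty^{1/2})$.*

*Proof.* The first claim follows from Lemma 2.1(3), and (3.3) follows from (2.6).

We also have $M_W\le G(\min W_0)$. Using this for small velocities and the integrand of (3.3) for large ones gives $\|n\|_\infty\le C(1+\|W-W_0\|_\infty)^{3/2}$. By (2.2), it follows that
$$
\|n\|_\infty\le C(1+\|\rho\|_\infty+\|n\|_\infty)^{1/2},
$$
which implies the last claim. ∎

## 4 Stability

Fix a solution of (1.3) on $[0,T]$ with datum $F_0$. Constants may now depend on this solution. Write $n=n[W(t)]$, $R_t=R_{W(t)}$, $\mathcal B_t=\mathcal B_{W(t)}$ and $j=\int vF\,dv$. Set

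$$
\mathcal T=v\cdot\nabla_x-\nabla W\cdot\nabla_v,\qquad\eta=\dot W-\langle\dot W\rangle .
$$

Since $\rho_F\in C^1([0,T];X)$, Proposition 3.1 gives $\sigma\in C^1([0,T];X)$. Hence

$$
|\dot W|+|\nabla\dot W|+|\nabla^2\dot W|\le C,\qquad\partial_tM=M'\eta.\tag{4.1}
$$

Writing $dv=\pi r^{-2}du\,d\ell$ and differentiating, we find

$$
r\partial_rn=-2n+\int M'\,(rW'-\ell/r^2)\,dv .
$$

The right side is continuous and bounded, so the same is true of $r\partial_r\sigma$. Since $\Lambda''=\frac12(\Delta W+W'/r)$, the function $\Lambda''$ is $C^1$ in $(t,y)$ for $y>0$, and

$$
|\partial_t\Lambda''|+|y\Lambda'''|\le C.\tag{4.2}
$$

### 4.1 The corrector

On $\{J>0,\ \ell>0\}$, the angle $\vartheta\in\mathbb R/\pi\mathbb Z$ of the point $z$ is a $C^1$ function of $(t,z)$. Indeed it is determined by
$$
D\cos2\vartheta=y_++y_--2y,\qquad D\sin2\vartheta=2m\,x\cdot v .
$$
For radial $h$ define

$$
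\psi_t[h](z)=\int_0^\vartheta\Big(h\big(\sqrt{y(\vartheta')}\big)-\langle h\rangle\Big)\,m(\vartheta')\,d\vartheta' .
$$

The integrand is even, $\pi$-periodic and has mean zero. Thus $\psi_t[h]$ is well defined and odd in $v$. It satisfies $\mathcal T\psi_t[h]=h-\langle h\rangle$ and $|\psi_t[h]|\le C\|h\|_\infty$.

We need derivative bounds that are uniform near circular orbits, near the origin and at infinity.

**Lemma 4.1.** *Let $h\in C^2$ be radial and independent of time, with $|\nabla h|+|\nabla^2h|\le1$. The following hold on $\{J>0,\ell>0\}$.*

1. *$|\partial_e\tau|\le C/D$ and $|\partial_e\langle h\rangle|\le C$.*
2. *$|u|+|h-\langle h\rangle|+|\psi_t[h]|\le C\sqrt J$, and $|\partial_u\psi_t[h]|\le C$ at fixed $(r,\ell)$.*
3. *At fixed $z$, $|\partial_t\tau|\le C$ and $|\partial_t\langle h\rangle|+|\partial_t\psi_t[h]|\le C\langle z\rangle$.*

*Proof.* As a function of $y$, $h$ satisfies $|h_y|\le C\min(1,y^{-1/2})$ and $|yh_{yy}|\le C$. Along an orbit, therefore,

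$$
|h-\langle h\rangle|\le C\min\big(D,\ D/\sqrt{y_+}\big).\tag{4.3}
$$

Let $m_-=m(0)$ and $m_+=m(\pi/2)$, so that $P'(y_\pm)=\mp D/m_\pm^2$.

(1) Differentiating $P(y_\pm)=0$ gives $\partial_ey_\pm=\pm2m_\pm^2y_\pm/D$. Hence every fixed convex combination $\tilde y$ of $y_-$ and $y_+$ satisfies $|\partial_e\tilde y|\le C\tilde y/D$. By (2.4) and (4.2), $|\partial_em|\le C/D$ at fixed angle. This bounds $\partial_e\tau$. Next,

$$
\tau\,\partial_e\langle h\rangle=\int h_y\,\partial_ey(\vartheta)\,m\,d\vartheta+\int(h-\langle h\rangle)\,\partial_em\,d\vartheta.\tag{4.4}
$$

The second integral is bounded by (4.3). The first is $O(y_+/D)$, which suffices when $D\ge y_+/2$.

When $D<y_+/2$, the bounded function $h_ym$ varies by $O(D/y_+)$ along the orbit. Replacing it by a constant changes the first integral by $O(1)$. Since also $|m_+-m_-|\le CD/y_+$, we have

$$
\int\partial_ey(\vartheta)\,d\vartheta=\pi\,\frac{m_+^2y_+-m_-^2y_-}D=O(1).
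$$

This proves (1).

(2) We have $u=D\sin\vartheta\cos\vartheta/(m\sqrt y)=O(D/\sqrt{y_+})$. Together with (4.3) and Lemma 2.1, this gives the first bound.

At fixed $(r,\ell)$ we have $\partial_u=u\partial_e$. Differentiating the relation $y=y(\vartheta)$ with $y$ fixed gives

$$
2D\sin\vartheta\cos\vartheta\,\partial_e\vartheta=-\cos^2\vartheta\,\partial_ey_--\sin^2\vartheta\,\partial_ey_+=O(y/D).
$$

So $|u\,\partial_e\vartheta|\le C\sqrt y/D$. By (4.3), the upper limit of integration contributes $O(1)$ to $\partial_u\psi_t[h]$.

Using $|h_y|\le Cy^{-1/2}$, (4.3) and (4.4), the $e$-derivative of the integrand is $O(\sqrt{y_+}/D)$. After multiplication by $u$, this contributes $O(1)$ as well.

(3) At fixed $z$ we have $\partial_tP(\tilde y)=2\tilde y\,\big(\dot W(r)-\dot W(\sqrt{\tilde y})\big)$. By (4.1), $\dot W$ is Lipschitz as a function of $y$. It follows that

$$
|\partial_ty_-|\le Cy_-\sin^2\vartheta,\qquad|\partial_ty_+|\le Cy_+\cos^2\vartheta,
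$$

where $\vartheta$ is the angle of $z$. Thus $|\partial_t\tilde y|\le C\tilde y$ for all fixed convex combinations.

At a fixed integration angle, this gives $|\partial_tm|\le C$ and $|\partial_th(\sqrt{y(\vartheta')})|\le C\sqrt{y_+}$. The bounds on $\partial_t\tau$ and $\partial_t\langle h\rangle$ follow, because $\sqrt{y_+}\le C\langle z\rangle$.

Finally, differentiating $y=y(\vartheta)$ in time gives $|\partial_t\vartheta|\le Cy_+/D$. By (4.3), the upper limit contributes $O(\sqrt{y_+})$ to $\partial_t\psi_t[h]$. ∎

**Proposition 4.2.** *The function $\psi(t)=\psi_t[\dot W(t)]$ is odd in $v$ and Lipschitz in $t$. It satisfies*

$$
\mathcal T\psi=\eta,\qquad|\psi|+|\eta|\le C\sqrt J,\qquad|\partial_u\psi|\le C,\qquad|\partial_t\psi|\le C\langle z\rangle .
$$

*Proof.* By (4.1) and Lemma 4.1, it suffices to prove

$$
\|\dot W(t)-\dot W(s)\|_\infty\le C|t-s|.\tag{4.5}
$$

At fixed $z$ we have $\partial_te^0=\tau\eta/\tau^0=O(\min(1,D))$. By Lemma 2.1, $D^2\asymp J(J+\sqrt\ell)$. So $D$ is comparable to the corresponding length for the orbit $(e^0,\ell)$ of $W_0$. Lemma 4.1(1) at time zero then gives $|\partial_t\tau^0|\le C$.

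With (H2) and Lemma 4.1(3), we obtain $|\partial_tM'|\le C\langle z\rangle^{-16}$, and then

$$
\|(\mathcal B_t-\mathcal B_s)\dot W(s)\|_X\le C|t-s| .
$$

Differentiating the field equation and using $\partial_t\rho_F=-\operatorname{div}j$ gives

$$
(I+\Delta^{-1}\mathcal B_t)\dot W(t)=\int_r^\infty j_{\rm rad}(t,r')\,dr',
$$

where $j_{\rm rad}$ is the radial component of $j$. The right side is Lipschitz in time with values in $Y$. Subtracting the equations at times $t$ and $s$, we get

$$
\big\|(I+\Delta^{-1}\mathcal B_t)\big(\dot W(t)-\dot W(s)\big)\big\|_\infty\le C|t-s| .
$$

On $Y$, the operator $I+\Delta^{-1}\mathcal B_t$ has the inverse $I-\Delta^{-1}D\mathcal F(\sigma(t))^{-1}\mathcal B_t$. By Proposition 3.1 this inverse is bounded uniformly on $[0,T]$, which proves (4.5). ∎

### 4.2 The modulated energy

Let $(f,g)$ be as in Theorem 1.3. Set $\varphi=U-\Phi$, $q=\sqrt f-\sqrt F$ and $w=1+|v|^2/2$. Define

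$$
b=\int_M^g\big(e-R_t(\gamma(s),\ell)\big)\,ds,\qquad\mathcal H(t)=\int wq^2\,dz+\int b\,dz+\frac12\|\nabla\varphi\|_2^2 .
$$

If $s>M=G(e^0)$, then $\gamma(s)\le e^0$, and so $R_t(\gamma(s),\ell)\le e$. The reverse inequalities hold for $s<M$. Hence $b\ge0$. Also $\mathcal H(0)=\mathcal H_0$.

The elementary bound $\int_0^g\gamma_+\,ds\le\langle z\rangle^2g+\int_{\langle z\rangle^2}^\infty G$, together with (2.6) and the energy inequality, shows that $\mathcal H\in L^\infty(0,T)$.

**Lemma 4.3.** *We have*

$$
\|f-F\|_1+\|\langle z\rangle^2(g-M)\|_1\le C(\mathcal H^{1/2}+\mathcal H),
$$

$$
\Big\|\int(|f-F|+|g-M|)\,dv\Big\|_{3/2}\le C(\mathcal H^{1/2}+\mathcal H^{2/3}).
$$

*Proof.* Fix $z$ and $a>0$, and consider the values of $s$ between $M$ and $g$. Those with $|e-R_t(\gamma(s),\ell)|\ge a$ form a set of measure at most $b/a$. The others satisfy $|\gamma(s)-e^0|<Ca$, so they lie in $[G(e^0+Ca),G(e^0-Ca)]$.

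If $a\le c\langle z\rangle^2$ with $c$ small, (H2) therefore gives
$$
|g-M|\le b/a+Ca\langle z\rangle^{-16}.
$$
Optimizing in $a$, we obtain

$$
|g-M|\le C\langle z\rangle^{-8}\sqrt b+C\langle z\rangle^{-2}b.\tag{4.6}
$$

For the ions, $|f-F|\le2\sqrt F|q|+q^2$. The first estimate now follows from the Cauchy–Schwarz inequality.

Since $f$ and $g$ are bounded, these bounds also give $|f-F|+|g-M|\le\langle z\rangle^{-8}k_1+k_2$, where
$$
0\le k_2\le C,\qquad \|k_1\|_2^2+\int\langle v\rangle^2k_2\,dz\le C\mathcal H .
$$
The velocity integral of the first term is $O(\mathcal H^{1/2})$ in $L^1\cap L^2$. That of the second is $O(\mathcal H)$ in $L^1$, and $O(\mathcal H^{3/5})$ in $L^{5/3}$ by (2.3). Interpolation gives the second estimate. ∎

**Lemma 4.4.** *For $t\in[0,T]$,*

$$
\mathcal H(t)\le\mathcal H_0+\int_0^t(\mathcal L+C\mathcal H)\,ds,\qquad\mathcal L:=\int\eta\,(g-M+\varphi M')\,dz .
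$$

*In particular $\mathcal H\le C$ on $[0,T]$, uniformly in $\varepsilon$.*

*Proof.* *Step 1: the limit system conserves energy.* By Lemma 2.1(3) and (2.5),
$$
\frac d{dt}\int eM\,dz=\int\langle\dot W\rangle M\,dz=\int\dot Wn\,dx .
$$
So the electron part of $\mathcal E[F,M]$, which equals $\int eM+\int\Phi n$, has derivative $\int\Phi\,\dot n$. The ion part has derivative $-\int\Phi\,\partial_t\rho_F$. The field part has derivative $\int\Phi\,(\partial_t\rho_F-\dot n)$. These three terms sum to zero.

*Step 2: an identity.* Define

$$
C_t(\xi,\ell)=-\int_0^\xi R_t(\gamma(s),\ell)\,ds,\qquad\mathcal C(t)=\int\big(C_t(g,\ell)-C_t(M,\ell)\big)\,dz .
$$

Expand $\|\nabla\varphi\|_2^2$ using the Poisson equations, and write $f-F=q^2+2\sqrt Fq$. This gives

$$
\mathcal H=\mathcal E[f,g]-\mathcal E[F,M]+\mathcal C+\mathcal I,\tag{4.7}
$$

where

$$
\mathcal I=\int(1-\Phi)(f-F)\,dz-2\int w\sqrt F\,q\,dz .
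$$

*Step 3: the Casimir term.* By Lemmas 2.2 and 2.1(3), replacing $(g,M)$ by $(g_0,M_0)$ does not change $\mathcal C(t)$. So only the explicit time dependence of $C_t$ contributes to the derivative. By (2.5),

$$
\dot{\mathcal C}=-\int\!\!\int_M^g\langle\dot W\rangle\big(R_t(\gamma(s),\ell),\ell\big)\,ds\,dz .
$$

By Lemma 4.1(1), $\langle\dot W\rangle$ is Lipschitz in the energy, uniformly in $\ell$. Therefore

$$
\dot{\mathcal C}=-\int\langle\dot W\rangle\,(g-M)\,dz+O\Big(\int b\,dz\Big).\tag{4.8}
$$

*Step 4: the ion term.* Test the equation for $f$ with $1-\Phi$, and the equation for $\sqrt f$ with $w\sqrt F\in C^1_c$. Using $2\int\sqrt F\,\nabla_v(w\sqrt F)\,dv=j$, we obtain

$$
\begin{aligned}
\dot{\mathcal I}={}&-\int\dot\Phi\,(\rho_f-\rho_F)\,dx+\int\nabla\varphi\cdot j\,dx\\
&-\int v\cdot\nabla\Phi\,q^2\,dz+2\int q\,\nabla\varphi\cdot\nabla_v(w\sqrt F)\,dz .
\end{aligned}
$$

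The last two terms are $O(\mathcal H)$. Since $-\operatorname{div}j=-\Delta\dot\Phi+\dot n$, we also have

$$
\int\nabla\varphi\cdot j\,dx=\int\dot\Phi\,\big[(\rho_f-\rho_F)-(\rho_g-n)\big]dx+\int\varphi\,\dot n\,dx .
$$

With $\dot W=-\dot\Phi$ and (4.1), it follows that

$$
\dot{\mathcal I}=\int\dot W(g-M)\,dz+\int\varphi M'\eta\,dz+O(\mathcal H).\tag{4.9}
$$

*Step 5: conclusion.* Combining (4.7)–(4.9) with the energy inequality proves the first claim.

By Lemma 4.3 and $\|\varphi\|_6\le C\|\nabla\varphi\|_2$, we have $|\mathcal L|\le C(1+\mathcal H)$. The second claim follows from Grönwall's inequality. ∎

### 4.3 Averaging the linear term

**Proposition 4.5.** *For $t\in[0,T]$, we have $\mathcal H(t)\le C(\mathcal H_0+\varepsilon^2)$.*

*Proof.* We first turn $\psi$ into a test function. Choose $\chi_\delta\in C_c^\infty(0,\infty)$ equal to $1$ on $[\delta,1/\delta]$, with $0\le\chi_\delta\le1$ and $|s\chi_\delta'(s)|\le C$. Put
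$$
\zeta_\delta=\chi_\delta(J)\chi_\delta(\ell),\qquad\psi_\delta=\zeta_\delta\psi .
$$
Then $\psi_\delta$ is Lipschitz, compactly supported and odd in $v$, and $\mathcal T\psi_\delta=\zeta_\delta\eta$.

The derivatives $\partial_uJ=\tau u$ and $\partial_tJ=\tau\eta$ are $O(\sqrt J)$. Proposition 4.2 therefore gives, uniformly in $\delta$,

$$
|\psi_\delta|+|\partial_t\psi_\delta|\le C\langle z\rangle,\qquad|\partial_u\psi_\delta|\le C.\tag{4.10}
$$

The force on the electrons is $-\nabla W+\nabla\varphi$, and $\varphi$ is radial. Hence

$$
\varepsilon\frac d{dt}\int\psi_\delta\,g\,dz=\int\big(\varepsilon\,\partial_t\psi_\delta+\zeta_\delta\eta+\partial_r\varphi\,\partial_u\psi_\delta\big)\,g\,dz .
$$

We now subtract the contribution of $M$. By parity, $\int\psi_\delta M=\int\partial_t\psi_\delta\,M=0$. Since $\mathcal TM=0$, we also have $\int\zeta_\delta\eta M=0$. Finally $\partial_uM=uM'$ and $\mathcal TM'=0$, so two integrations by parts give

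$$
\int\partial_r\varphi\,\partial_u\psi_\delta\,M\,dz=-\int(\mathcal T\varphi)\,\psi_\delta M'\,dz=\int\varphi\,\zeta_\delta\eta\,M'\,dz .
$$

It follows that

$$
\begin{aligned}
\int\zeta_\delta\eta\,(g-M+\varphi M')\,dz={}&\varepsilon\frac d{dt}\int\psi_\delta(g-M)\,dz-\varepsilon\int\partial_t\psi_\delta\,(g-M)\,dz\\
&-\int\partial_r\varphi\,\partial_u\psi_\delta\,(g-M)\,dz .
\end{aligned}
$$

Recall that $\mathcal H\le C$. The Hardy–Littlewood–Sobolev inequality and Lemma 4.3 give
$$
\|\nabla\varphi\|_3\le C\|\Delta\varphi\|_{3/2}\le C\sqrt{\mathcal H}.
$$
By (4.10), Hölder's inequality and Lemma 4.3, the last integral above is $O(\mathcal H)$. The other two integrals on the right are $O(\sqrt{\mathcal H})$.

Integrate in time and let $\delta\to0$. By dominated convergence,

$$
\int_0^t\mathcal L\,ds\le C\varepsilon\big(\sqrt{\mathcal H(t)}+\sqrt{\mathcal H_0}\big)+C\int_0^t\big(\varepsilon\sqrt{\mathcal H}+\mathcal H\big)\,ds .
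$$

We insert this in Lemma 4.4 and conclude by the inequalities of Young and Grönwall. ∎

## 5 Growth Estimates on the Densities

Consider a solution of (1.3). Let $V(t)$ be the largest ion speed on $[0,t]$. We bound it by an argument due to Horst [15].

**Lemma 5.1.** *There is $C$, depending only on $F_0$ and on an upper bound for $\int M_0$, such that*

$$
V(t)^2\le C\Big(1+V(t)+\sup_{[0,t]}\|n\|_\infty^{1/3}\Big).\tag{5.1}
$$

*Consequently $V$, $\|\rho_F\|_\infty$ and $\|n\|_\infty$ are bounded on the whole interval of existence.*

*Proof.* Let $\xi$ be a Cartesian coordinate of an ion characteristic. By (2.2),

$$
|\ddot\xi|\le k(\xi):=C\min\{\xi^{-2},\ S^{2/3}\},\qquad S=\sup_{[0,t]}\|\sigma\|_\infty .
$$

On an interval where $\dot\xi\ne0$, the quantity $\dot\xi^2$ changes by at most $2\int_{\mathbb R}k\le CS^{1/3}$. Apply this on the maximal such interval ending at a given time. That interval starts either at time $0$ or at a zero of $\dot\xi$, so $V^2\le C(1+S^{1/3})$.

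Since $\|\rho_F\|_\infty\le CV^3$, we obtain (5.1). Lemma 3.2 gives $\|n\|_\infty\le C(1+V^{3/2})$, and the bounds follow. ∎

## 6 Proofs of the Main Results

### 6.1 Proof of Theorem 1.2

*Local existence and uniqueness.* By (H3) and Proposition 3.1, $\mathcal F^{-1}$ is defined and Lipschitz on a closed ball of $X$ centred at $\rho_{F_0}$. Let $\rho$ be a continuous path in this ball on $[0,T]$, and put $\Phi=-\Delta^{-1}\mathcal F^{-1}(\rho)$.

By (2.1), the characteristic flow of $\Phi$ is $C^1$. It depends on $\rho$ with Lipschitz constant $CT$ in the supremum norm. Transporting $F_0\in C^1_c$ along it yields a new density. This density stays within $CT$ of $\rho_{F_0}$ in $X$, and it also depends on $\rho$ with Lipschitz constant $CT$. For small $T$ we have a contraction, which gives a unique maximal solution.

*Part (1).* Suppose that $T_*<\infty$ and that $\kappa(W(t_k))\ge c>0$ along a sequence $t_k\to T_*$.

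By Lemma 5.1 and (3.3), $\sigma$ is bounded in $X$ on $[0,T_*)$. Hence $\nabla^2\Phi$ and $\nabla_zF$ are bounded, and $\rho_F(t)$ has a limit $\rho_*$ in $X$ as $t\to T_*$.

After extracting a subsequence, $\Phi(t_k)$ converges in $Y$. The operators $\mathcal B_W$ are uniformly bounded on the segments joining the potentials $W(t_k)$. So (3.1) shows that $n(t_k)$ converges in $X$.

Thus $\sigma(t_k)\to\sigma_*\in\mathcal A$, and $\rho_*=\mathcal F(\sigma_*)$. By Proposition 3.1(3), $\sigma(t)\to\sigma_*$ as $t\to T_*$. The solution therefore extends to $T_*$, and the local construction continues it further. This contradicts maximality.

*Part (2).* As long as $\|n\|_\infty\le\lambda$, estimates (5.1) and (2.2) give $\|\Phi\|_\infty\le K/4$ for some $K=K(F_0,\lambda)$. Then $2\|W-W_0\|_\infty\le K$. By (3.3) and (1.4), it follows that $\|n\|_\infty\le\lambda-c$ for a fixed $c>0$.

This bound holds at $t=0$, so by continuity it holds on $[0,T_*)$. Therefore $\Delta W=\Delta\Psi+\rho_F-n\ge c$. This implies $W'\ge0$, and hence $\kappa(W)\ge c$. By part (1), $T_*=\infty$. ∎

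### 6.2 Proof of Theorem 1.3

Proposition 4.5 gives $\mathcal H\le C(\mathcal H_0+\varepsilon^2)$. Estimate (1.5) then follows from the definition of $\mathcal H$ and Lemma 4.3. ∎

### 6.3 Proof of Corollary 1.6

By Theorem 1.3, the limit is $(n(t),\Phi(t))$. Let $A_0=a(2\pi\theta)^{3/2}$.

We first identify the only possible constants in (1.2). If $h\in Y$, then $\langle h\rangle\to0$ as $y_+\to\infty$, because $y(\vartheta)\ge y_+\sin^2\vartheta$. Integrate (2.5) along the segment from $W_0$ to $W(t)$. The pair $(J,\ell)$ is constant along the way, so Lemma 2.1(1) shows that $e-e^0\to0$ as $|z|\to\infty$. Hence

$$
n(t)\exp(W(t)/\theta)\to A_0\qquad\text{as }|x|\to\infty .
$$

Since $W(t)\to\infty$ at infinity, (1.2) can hold only with temperature $\theta$ and normalization $A_0$.

To exclude this case, let $h=\dot W(0)$ and

$$
d(t)=\int h\,\big(n(t)-A_0\exp(-W(t)/\theta)\big)\,dx .
$$

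Then $d(0)=0$. At time zero $M'=-M_0/\theta$, so (4.1) and Lemma 2.1(3) give

$$
d'(0)=\frac1\theta\int M_0\,h\,\langle h\rangle\,dz=\frac1\theta\int M_0\,\langle h\rangle^2dz .
$$

Suppose that $d'(0)=0$. By continuity, $\langle h\rangle$ then vanishes on every orbit. Each radius $r>0$ carries a circular orbit, on which $\langle h\rangle=h(r)$. So $h=0$.

The differentiated field equation now gives $\operatorname{div}j(0)=0$. A continuous radial vector field with zero divergence vanishes, which contradicts the hypothesis. Thus $d'(0)>0$, and $d(t)\neq0$ for all small $t>0$. ∎

### 6.4 Proof of Theorem 1.7

The potential $W_0$ increases to $0$. Choose $r_0$ with $W_0(r_0)\ge e_F/4$.

Let $\tilde\Psi$ be smooth and radial, equal to zero on the ball $B_{2r_0}$, with $\Delta\tilde\Psi\ge0$ everywhere and $\Delta\tilde\Psi=1$ for large $r$. Then $\tilde\Psi+W_0$ is admissible and defines the same $M_0$. Let $(F,\Phi)$ solve (1.3) with the confinement $\tilde\Psi$. Choose $T>0$ such that $\|\Phi(t)-\Phi_0\|_\infty\le|e_F|/4$ on $[0,T]$.

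Since $\gamma\le e_F$, estimate (2.6) gives $R_t(\gamma(s),\ell)\le3e_F/4$ for all $s>0$. Outside $B_{r_0}$ we have $-\Phi\ge e_F/2$. Hence $M$ is supported in $\{|x|\le r_0\}$ and is unaffected by $\tilde\Psi$. So $(F,\Phi)$ solves (1.3) with $\Psi=0$.

Now let $(f,g)$ solve (1.1) with $\Psi=0$. Define $b$ using the confined reference solution, and replace it in $\mathcal H$ by $b^\flat=b-\tilde\Psi g$. Then $b^\flat=b$ on $B_{2r_0}$, and

$$
b^\flat\ge\big(|v|^2/2+|e_F|/4\big)\,g\qquad\text{for }|x|\ge r_0.\tag{6.1}
$$

The argument of Section 4 requires three changes.

1. Lemma 4.3 holds with $\langle v\rangle$ in place of $\langle z\rangle$. We use (4.6) inside $B_{r_0}$ and (6.1) outside.
2. Identity (4.7) holds with the unconfined energy, because both sides lose the term $\int\tilde\Psi g$. Outside $B_{r_0}$, the integrand of the remainder in (4.8) is at most $2\|\dot W\|_\infty\,g\le Cb^\flat$. So Lemma 4.4 remains valid.
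3. In Proposition 4.5 we use the test function $\chi(x)\psi_\delta$, where $\chi$ is radial, equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}$. The confined and unconfined forces agree on its support. The difference $\mathcal T(\chi\psi_\delta)-\zeta_\delta\eta$ vanishes on $B_{r_0}$ and is $O(\langle v\rangle^2)$ elsewhere. By (6.1), it contributes $O(\mathcal H)$.

We again obtain $\mathcal H\le C(\mathcal H_0+\varepsilon^2)$, and hence (1.5). ∎
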